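\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}

\renewcommand{\tilde}{\widetilde}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}
\title{On the Simplicial Volume of Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the simplicial volume of a complex projective manifold $X$ of dimension $n$ is at most $(4\pi)^n\vol(K_X)$. In particular, a projective manifold of positive simplicial volume is of general type.
\end{abstract}
\maketitle

Gromov's simplicial volume and the volume of the canonical divisor are two ways of extending to higher dimensions the number $2g-2$ attached to a curve of genus $g\geq 1$. The first is a homotopy invariant and the second is a birational invariant. Let $X$ be a smooth complex projective variety of dimension $n\geq 1$. Its {\it simplicial volume} $\|X\|$ is the infimum of $\sum |a_s|$ over all real singular cycles $\sum a_s s$ that represent the fundamental class (cf. \cite{Gromov82}). Its {\it canonical volume} is
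$$\vol(K_X)=\limsup_{m\to\infty}\frac{h^0(X,mK_X)}{m^n/n!},$$
and $X$ is {\it of general type} if $\vol(K_X)>0$. For a curve we have $\|X\|=2\vol(K_X)$. In any dimension, both invariants are multiplicative under finite \'etale covers.

It is natural to expect that the canonical volume controls the simplicial volume. Zhang asked whether $\|X\|>0$ forces $X$ to be of general type (cf. \cite{Zhang17}). Neofytidis and Zhang proved this for K\"ahler threefolds, and they excluded the Kodaira dimensions $n-1$, $n-2$ and $n-3$ for projective $n$-folds. They also reduced the projective case to the nonvanishing conjecture and the amenability of fundamental groups in Kodaira dimension zero (cf. \cite{NZ21}). Proofs of nonvanishing and abundance have recently been announced; see for example \cite{Abundance26}. The quantitative problem is to prove an inequality $\|X\|\leq C(n)\vol(K_X)$. This is known when $K_X$ is nef. In that case the Aubin-Yau theorem provides metrics in the classes $2\pi c_1(K_X+\epsilon H)$, with $H$ ample, whose Ricci curvature is at least $-1$, and the main inequality of \cite{Gromov82} applies to them. For surfaces one can pass to a smooth minimal model; see \cite{MZZ26} for recent results in that dimension. From dimension three on, minimal models are singular and this argument no longer applies as it stands.

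In this note we prove the inequality for all projective manifolds, together with a version for bounded cohomology classes of lower degree. We use neither minimal models nor Ricci curvature. Instead we construct rapidly decaying holomorphic sections of $mK_X+H$ on the universal cover, and use their translates as a partition of unity in the smoothing technique of Gromov and of Besson, Courtois and Gallot (cf. \cite{Gromov82}, \cite{BCG91}). The twist $H$ stays fixed as $m$ grows, as in \cite{Siu98}, and positivity comes from the splitting $mK_X+H=K_X+(m-1)(K_X+\frac 1mH)+\frac 1mH$, which is used to lift sections for instance in \cite{Hacon14}. The iteration by H\"older's inequality is modeled on the $L^{2/m}$ extension theorem of \cite{BP10}. The use of $L^2$ sections on an infinite cover to create singularities at small cost goes back to Koll\'ar (cf. \cite{Kollar95}). The argument needs an ample divisor, so it does not treat non-projective K\"ahler manifolds.

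We first fix notation and collect the results that will be used. For $\beta\in H^j(X,\R)$, let $\|\beta\|_\infty$ be the infimum of the sup norms of the singular cocycles representing $\beta$. The class $\beta$ is {\it bounded} if $\|\beta\|_\infty<\infty$. If $H$ is ample, $D$ is a big $\Q$-divisor and $0\leq k\leq n$, we set
$$\langle D^k\rangle\cdot H^{n-k}=\sup\ M^k\cdot (g^*H)^{n-k},$$
where $g:Y\to X$ runs over the birational morphisms from smooth projective varieties and $M$ runs over the nef $\Q$-divisors on $Y$ such that $g^*D-M$ is effective. If $D$ is only pseudo-effective, we take the decreasing limit of these numbers for $D+\epsilon H$ as $\epsilon\to 0$. When $K_X$ is pseudo-effective, the {\it numerical dimension} $\nu(X)$ is the largest $k$ such that $\langle K_X^k\rangle\cdot H^{n-k}>0$. We write $p:\tilde X\to X$ for the universal cover and $\Gamma$ for its group of deck transformations. Bundles and metrics on $X$ are pulled back to $\tilde X$ without change of notation. The curvature form $\Theta_F$ of a Hermitian line bundle $F$ is normalized to represent $2\pi c_1(F)$. The following facts are standard.
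\begin{enumerate}
\item[(i)] If $\beta\in H^{2n}(X,\R)$ takes the value $1$ on the fundamental class, then $\|X\|=1/\|\beta\|_\infty$ (cf. \cite{Gromov82}, \cite{Frigerio17}).

\item[(ii)] The classifying map $X\to B\Gamma$ induces an isometric isomorphism on bounded cohomology (cf. \cite{Gromov82}, \cite{Frigerio17}). Thus a class $\beta\in H^j(X,\R)$ with $\|\beta\|_\infty<b$ is induced by a $\Gamma$-invariant homogeneous cocycle $f:\Gamma^{j+1}\to [-b,b]$.

\item[(iii)] With $\beta$ and $f$ as in (ii), let $g:Y\to X$ be a morphism from a smooth projective variety and let $\tilde Y=Y\times_X\tilde X$. Let $\mu$ be a compactly supported $C^2$ function on $\tilde Y$ whose translates $\mu_\gamma(y)=\mu(\gamma^{-1}y)$ have sum $1$. Then
$$\Omega=\sum_{\gamma_0,\ldots,\gamma_j}f(\gamma_0,\ldots,\gamma_j)\,\mu_{\gamma_0}\,d\mu_{\gamma_1}\wedge\cdots\wedge d\mu_{\gamma_j}$$
descends to a closed form on $Y$ representing $g^*\beta$. Indeed, for smooth $\mu$ this formula is an equivariant cochain map from the standard resolution of $\R$ to the de Rham complex of $\tilde Y$ which is the identity on constants. It therefore induces the natural map $H^j(\Gamma,\R)\to H^j(Y,\R)$. The $C^2$ case follows by approximation.

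\item[(iv)] The numbers $\langle D^k\rangle\cdot H^{n-k}$ are finite, and $\langle D^n\rangle=\vol(D)$ (cf. \cite{BDPP13}, \cite{BFJ09}).

\item[(v)] If $X$ is not uniruled, then $K_X$ is pseudo-effective (cf. \cite{BDPP13}). In this case every sufficiently large multiple $H$ of a given ample divisor satisfies $H^0(X,mK_X+H)\neq 0$ for all $m\geq 1$ (cf. \cite[\S 11.2]{Lazarsfeld04}).

\item[(vi)] Let $F$ be a Hermitian line bundle on a complete K\"ahler manifold $(W,\omega)$ of dimension $n$. Let $\varphi$ be a quasi-plurisubharmonic function with $\Theta_F+\ddb\varphi\geq\epsilon\omega$ for some $\epsilon>0$. If $v$ is a $\bar\partial$-closed $F$-valued $(n,1)$-form with $\int_W|v|^2e^{-\varphi}<\infty$, then $v=\bar\partial\zeta$ for some $\zeta$ with $\int_W|\zeta|^2e^{-\varphi}<\infty$ (cf. \cite[5.1]{Demailly82}).

\item[(vii)] If $H$ is a sufficiently large multiple of a given ample divisor, then the $L^2$ holomorphic sections of $H$ on $\tilde X$ have no common zero. This is the usual application of (vi) to a cut-off of the weight $n\log|z|^2$, in coordinate balls lifted from a finite atlas of $X$.
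\end{enumerate}
Our result is the following, where $c_k=(2\pi)^k\binom{2k}{k}^{1/2}\leq(4\pi)^k$.

\begin{thm}
Let $X$ be a smooth complex projective variety of dimension $n\geq 1$. Then
$$\|X\|\leq c_n\vol(K_X).$$
Suppose moreover that $X$ is not uniruled, that $H$ is ample and that $\beta\in H^j(X,\R)$ is a bounded class.
\begin{enumerate}
\item[(a)] If $j=2k$ with $1\leq k\leq n$, then
$$|\beta\cdot H^{n-k}|\leq c_k\,\|\beta\|_\infty\,\langle K_X^k\rangle\cdot H^{n-k}.$$
\item[(b)] If $j>2\nu(X)$, then $\beta=0$.
\end{enumerate}
\end{thm}

Thus $X$ is of general type as soon as it admits a continuous map of nonzero degree to a closed oriented manifold of positive simplicial volume. For $k=1$, part (a) gives the Milnor-Wood type inequality $|\beta\cdot H^{n-1}|\leq c_1\|\beta\|_\infty K_X\cdot H^{n-1}$. Products of an abelian variety with curves of genus at least two show that the range in (b) cannot be enlarged. We do not claim that the constants $c_k$ are optimal.

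\begin{proof}
Suppose first that $X$ is uniruled. Resolving the maximal rationally connected fibration gives a birational morphism $X'\to X$ and a morphism $X'\to T$ with rationally connected general fiber, where $X'$ and $T$ are smooth and projective and $\dim T<n$. Both morphisms induce isomorphisms of fundamental groups (cf. \cite[5.2]{Kollar93}). By (ii), the pull-back to $X'$ of a bounded class in $H^{2n}(X,\R)$ comes from $H^{2n}(T,\R)=0$. Hence $\|X\|=0$ by (i), as was already observed in \cite{NZ21}.

From now on $X$ is not uniruled. By (i) and (iv), the first assertion follows from the case $k=n$ of (a), so it is enough to prove (a) and (b). These statements are unchanged if $H$ is replaced by a multiple. We may thus assume that $H$ is very ample and satisfies (v) and (vii). Choose a metric on $H$ with $\omega=\Theta_H>0$, and give $K_X$ the metric induced by $\omega$. Integrals over $\tilde X$ are taken with respect to the volume form of the complete metric $\omega$. Fix an integer $m\geq 2$ and put $L=mK_X+H$.

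We claim that there are numbers $q'>0$, arbitrarily close to $m$, for which $L$ has a nonzero holomorphic section $\sigma$ on $\tilde X$ with
\begin{equation}\label{decay}
\int_{\tilde X}|\sigma|^{2/q'}<\infty .
\end{equation}
If $\Gamma$ is finite, this follows from (v). We therefore assume, while proving the claim, that $\tilde X$ is not compact. Let $s_0$ be the pull-back of a nonzero section of $L$ on $X$, and choose $x_0\in\tilde X$ with $s_0(x_0)\neq 0$.

Let $V$ be the Hilbert space of $L^2$ holomorphic sections of $H$ on $\tilde X$. Let $V'\subset V$ be the closed subspace of sections vanishing to order at least $2mn$ at $x_0$. Denote by $B$ and $B'$ the Bergman functions of $V$ and $V'$, that is, the sums of the squared pointwise norms of the members of an orthonormal basis. The function $B$ is continuous and $\Gamma$-invariant, and it is positive by (vii). So it lies between two positive constants. As $V'$ has finite codimension, $B-B'$ is a finite sum of functions $|e|^2$ with $e\in V$. Each of these tends to $0$ at infinity, because the mean value inequality holds on $\tilde X$ with uniform constants. It follows that the zero set of $B'$ is compact. The function $\psi=\log (B'/\sup B)$ is continuous outside this compact set and satisfies
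$$\psi\leq 0,\qquad \omega+\ddb\psi\geq 0,\qquad \psi\leq 2mn\log|z|^2+O(1),$$
where the last inequality holds in local coordinates $z$ centered at $x_0$. Let $\chi$ be a smooth compactly supported function which equals $1$ on a neighborhood of $\{B'=0\}$.

Put $\theta=1-\frac1m$. We construct inductively holomorphic sections $s_1,s_2,\ldots$ of $L$ on $\tilde X$ such that
\begin{equation}\label{step}
s_{l+1}(x_0)\neq 0\qquad\text{and}\qquad\int_{\tilde X}|s_{l+1}|^2\,|s_l|^{-2\theta}<\infty .
\end{equation}
Given $s_l$, let $F=L-K_X$ and $\varphi=\theta\log|s_l|^2+\frac1{2m}\psi$. Since $\Theta_F=\theta\,\Theta_L+\frac 1m\omega$, we have
$$\Theta_F+\ddb\varphi\geq\tfrac 1{2m}\,\omega .$$
View $v=\bar\partial(\chi s_l)$ as an $F$-valued $(n,1)$-form. It is supported in a compact set on which $\psi$ is bounded, and there $|v|^2e^{-\varphi}$ is at most a constant times $|s_l|^{2/m}$. By (vi), we have $v=\bar\partial\zeta$ with $\int|\zeta|^2e^{-\varphi}<\infty$. The section $s_{l+1}=\chi s_l-\zeta$ is holomorphic. Near $x_0$, the section $\zeta$ is holomorphic and $e^{-\varphi}$ is at least a positive constant times $|z|^{-2n}$. Hence $\zeta(x_0)=0$, and so $s_{l+1}(x_0)=s_l(x_0)\neq 0$. As $\psi\leq 0$, we also have
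$$\int_{\tilde X}|s_{l+1}|^2|s_l|^{-2\theta}\leq 2\int_{\tilde X}\chi^2|s_l|^{2/m}+2\int_{\tilde X}|\zeta|^2e^{-\varphi}<\infty ,$$
which proves \eqref{step}.

Let $q_l=m(1-\theta^l)$, so that $q_1=1$ and $q_{l+1}=1+\theta q_l$. Since $|s_0|$ is bounded, \eqref{step} gives $\int|s_1|^2<\infty$. By H\"older's inequality,
$$\int_{\tilde X}|s_{l+1}|^{2/q_{l+1}}\leq\Big(\int_{\tilde X}|s_{l+1}|^2|s_l|^{-2\theta}\Big)^{1/q_{l+1}}\Big(\int_{\tilde X}|s_l|^{2/q_l}\Big)^{\theta q_l/q_{l+1}} .$$
Thus $\int|s_l|^{2/q_l}<\infty$ for every $l\geq 1$. As $q_l\to m$, the claim follows.

Next we turn such a section into a partition of unity. Fix $0<q<m$, and choose $q'>q$ and $\sigma$ as in \eqref{decay}. Let $\gamma\sigma$ be the translate of $\sigma$ by $\gamma\in\Gamma$. Any positive power of the modulus of a holomorphic function is plurisubharmonic. The mean value inequality and \eqref{decay} therefore give
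\begin{equation}\label{sum}
\sum_{\gamma\in\Gamma}\ \sup_Q|\gamma\sigma|^{2/q'}<\infty
\end{equation}
for every compact set $Q\subset\tilde X$. The base ideal of the sections $\gamma\sigma$ is nonzero, coherent and $\Gamma$-invariant, so it descends to an ideal $\mathfrak b$ on $X$. Let $g:Y\to X$ be a log resolution of $\mathfrak b$, write $\mathfrak b\cdot\mathcal O_Y=\mathcal O_Y(-E)$, and choose a smooth metric on $M=g^*L-E$. Dividing the pull-back of $\gamma\sigma$ by the equation of $E$, we obtain sections $\sigma_\gamma$ of $M$ on $\tilde Y=Y\times_X\tilde X$. They are translates of one another and have no common zero. They also satisfy \eqref{sum} on compact subsets of $\tilde Y$, by the maximum principle on small polydiscs whose distinguished boundary avoids $E$.

Put $u_\gamma=\frac1q\log|\sigma_\gamma|^2$ and $\delta=q/q'<1$. Then $\sum e^{\delta u_\gamma}$ converges locally uniformly, and in particular $u_\gamma\to-\infty$ locally uniformly as $\gamma$ leaves the finite subsets of $\Gamma$. Hence $u=\max_\gamma u_\gamma$ is finite, continuous and $\Gamma$-invariant. As $Y$ is compact, there is a constant $C_0$ such that
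\begin{equation}\label{czero}
\sum_\gamma e^{\delta(u_\gamma-u)}\leq C_0 .
\end{equation}
Let $R\geq 4$ be an integer with $R(1-\delta)>1$. Writing $x_+=\max\{x,0\}$, we define a function $w$ on $\tilde Y$ by the equation
\begin{equation}\label{implicit}
\sum_\gamma\Big(1+\frac{u_\gamma-w}{R}\Big)_+^R=1 .
\end{equation}
As a function on $\tilde Y\times\R$, the left hand side is a locally finite sum. It is of class $C^{R-1}$, since the term indexed by $\gamma$ vanishes near the zeros of $\sigma_\gamma$. It is at least $1$ for $w=u$, it is $0$ for $w=u+R$, and its derivative in $w$ is negative wherever it is positive. So \eqref{implicit} has a unique solution $w\geq u$. This solution is $\Gamma$-invariant, and it is of class $C^{R-1}$ by the implicit function theorem. Set
$$t_\gamma=u_\gamma-w,\qquad r_\gamma=(1+t_\gamma/R)_+,\qquad \mu_\gamma=r_\gamma^R .$$
The $\mu_\gamma$ are the translates of one function and have sum $1$. Only finitely many of them are nonzero on a given compact set, and $\Gamma$ acts cocompactly, so each has compact support.

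Consider the following tensors, which descend to $Y$:
$$G=\sum_\gamma r_\gamma^{R-2}\,dt_\gamma\otimes dt_\gamma,\qquad \eta=\sum_\gamma r_\gamma^{R-2}\,i\partial t_\gamma\wedge\bar\partial t_\gamma,\qquad \kappa=\tfrac1q\Theta_M+\ddb w .$$
Here a term is understood to be zero where $r_\gamma=0$. If $J$ is the complex structure, then for every tangent vector $e$ we have
\begin{equation}\label{hermitian}
\tfrac12\big(G(e,e)+G(Je,Je)\big)=\eta(e,Je).
\end{equation}
Where $r_\gamma>0$, the section $\sigma_\gamma$ does not vanish, and so $\ddb t_\gamma=-\kappa$. Applying $\ddb$ to \eqref{implicit}, we obtain
$$\Big(1-\frac1R\Big)\eta=\Big(\sum_\gamma\mu_\gamma^{1-1/R}\Big)\kappa .$$
In particular $\kappa\geq 0$, so that $M$ is nef. Since $\mu_\gamma\leq e^{t_\gamma}\leq e^{u_\gamma-u}$, we have $\sum\mu_\gamma^\delta\leq C_0$ by \eqref{czero}. Combining this with $\sum\mu_\gamma=1$ by H\"older's inequality gives
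$$\sum_\gamma\mu_\gamma^{1-1/R}\leq C_0^{1/(R(1-\delta))}.$$
The constants $C_0$ and $\delta$ do not depend on $R$, and therefore
\begin{equation}\label{compare}
0\leq\eta\leq(1+\epsilon_R)\,\kappa,\qquad\text{where }\epsilon_R\to0\text{ as }R\to\infty .
\end{equation}

For $0\leq k\leq n$, let $P_k(m)=\langle(K_X+\frac1mH)^k\rangle\cdot H^{n-k}$. Since $M$ is nef and $g^*L-M$ is effective, we have $M^k\cdot(g^*H)^{n-k}\leq m^kP_k(m)$. Let $Z_k\subset Y$ be the intersection of $n-k$ general members of the free linear system $g^*|H|$. It is smooth of dimension $k$. The form $\kappa$ represents $\frac{2\pi}{q}c_1(M)$, so \eqref{compare} implies
\begin{equation}\label{mass}
\int_{Z_k}\eta^k\leq a^kP_k(m),\qquad\int_Y\eta^k\wedge g^*\omega^{n-k}\leq(2\pi)^{n-k}a^kP_k(m),
\end{equation}
where $a=2\pi(1+\epsilon_R)m/q$. For fixed $m$, we can make $a$ as close to $2\pi$ as we wish, by choosing first $q$ close to $m$ and then $R$ large.

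Now let $b>\|\beta\|_\infty$, where we may assume $1\leq j\leq 2n$. Let $\Omega$ be the representative of $g^*\beta$ given by (ii) and (iii) for the functions $\mu_\gamma$. Put $\xi_\gamma=r_\gamma^{R/2-1}dt_\gamma$, so that $d\mu_\gamma=\mu_\gamma^{1/2}\xi_\gamma$ and $G=\sum\xi_\gamma\otimes\xi_\gamma$. For tangent vectors $e_1,\ldots,e_j$, the Cauchy-Schwarz inequality and the Cauchy-Binet formula give
\begin{equation}\label{pointwise}
\begin{aligned}
|\Omega(e_1,\ldots,e_j)|&\leq b\sum_{\gamma_1,\ldots,\gamma_j}(\mu_{\gamma_1}\cdots\mu_{\gamma_j})^{1/2}\,\big|\det\big(\xi_{\gamma_h}(e_l)\big)\big|\\
&\leq b\,\Big(\sum_{\gamma_1,\ldots,\gamma_j}\det\big(\xi_{\gamma_h}(e_l)\big)^2\Big)^{1/2}\\
&= b\,\Big(j!\,\det\big(G(e_h,e_l)\big)\Big)^{1/2}.
\end{aligned}
\end{equation}

Suppose that $j=2k$. On a tangent space of $Z_k$, the forms $G$ and $J^*G$ have the same determinant. The determinant is log-concave on positive semidefinite matrices, so $\det G\leq\det\frac12(G+J^*G)$ there. By \eqref{hermitian}, the volume form of $\frac12(G+J^*G)$ on $Z_k$ is $\eta^k/k!$. It follows from \eqref{pointwise} and \eqref{mass} that
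$$|\beta\cdot H^{n-k}|=\Big|\int_{Z_k}\Omega\Big|\leq b\,\frac{\sqrt{(2k)!}}{k!}\int_{Z_k}\eta^k\leq b\binom{2k}{k}^{1/2}a^kP_k(m).$$
Letting $a\to2\pi$, then $m\to\infty$, and finally $b\to\|\beta\|_\infty$, we obtain (a).

To prove (b), let $k=\lfloor j/2\rfloor$ and $k'=\lceil j/2\rceil$, so that $k'>\nu(X)$. At a point where $g$ is a local isomorphism, let $\lambda_1\geq\cdots\geq\lambda_n\geq0$ be the eigenvalues of $\eta$ with respect to $g^*\omega$. Take a real orthonormal basis of eigenvectors, in which each $\lambda_h$ occurs twice. By \eqref{hermitian}, a basis vector $e$ belonging to $\lambda_h$ satisfies $G(e,e)\leq2\lambda_h$. By \eqref{pointwise} and Hadamard's inequality, every coefficient of $\Omega$ in this basis has absolute value at most
$$b\,(2^jj!)^{1/2}\,(\lambda_1\cdots\lambda_k)^{1/2}\,(\lambda_1\cdots\lambda_{k'})^{1/2}.$$
Moreover $\lambda_1\cdots\lambda_k\,g^*\omega^n\leq\binom nk\,\eta^k\wedge g^*\omega^{n-k}$, and likewise for $k'$. Let $\alpha$ be a smooth closed form of degree $2n-j$ on $X$, and choose $q$ and $R$ so that $a\leq 4\pi$. The Cauchy-Schwarz inequality and \eqref{mass} give
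$$\Big|\int_X\beta\cup[\alpha]\Big|=\Big|\int_Y\Omega\wedge g^*\alpha\Big|\leq C\,b\,P_k(m)^{1/2}P_{k'}(m)^{1/2},$$
where $C$ depends only on $n$ and on $\sup|\alpha|_\omega$. As $m\to\infty$, the number $P_k(m)$ stays bounded, while $P_{k'}(m)$ tends to $\langle K_X^{k'}\rangle\cdot H^{n-k'}=0$. Hence the left hand side vanishes for every $\alpha$, and $\beta=0$ by Poincar\'e duality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP10} B. Berndtsson and M. P\u aun, {\it Bergman kernels and subadjunction}. arXiv:1002.4145.

\bibitem{BCG91} G. Besson, G. Courtois and S. Gallot, {\it Volume et entropie minimale des espaces localement sym\'etriques}. Invent. Math. {\bf 103} (1991), 417--445.

\bibitem{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}. J. Algebraic Geom. {\bf 22} (2013), 201--248.

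\bibitem{BFJ09} S. Boucksom, C. Favre and M. Jonsson, {\it Differentiability of volumes of divisors and a problem of Teissier}. J. Algebraic Geom. {\bf 18} (2009), 279--308.

\bibitem{Demailly82} J.-P. Demailly, {\it Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}. Ann. Sci. \'Ecole Norm. Sup. {\bf 15} (1982), 457--511.

\bibitem{Frigerio17} R. Frigerio, {\it Bounded cohomology of discrete groups}. Math. Surveys Monogr. {\bf 227}, Amer. Math. Soc., 2017.

\bibitem{Gromov82} M. Gromov, {\it Volume and bounded cohomology}. Publ. Math. IH\'ES {\bf 56} (1982), 5--99.

\bibitem{Hacon14} C. D. Hacon, {\it On the log canonical inversion of adjunction}. Proc. Edinb. Math. Soc. {\bf 57} (2014), 139--143.

\bibitem{Kollar93} J. Koll\'ar, {\it Shafarevich maps and plurigenera of algebraic varieties}. Invent. Math. {\bf 113} (1993), 177--215.

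\bibitem{Kollar95} J. Koll\'ar, {\it Shafarevich maps and automorphic forms}. Princeton University Press, 1995.

\bibitem{Lazarsfeld04} R. Lazarsfeld, {\it Positivity in algebraic geometry II}. Springer, 2004.

\bibitem{Abundance26} {\it Log abundance via pluricanonical nonvanishing}. Preprint, arXiv:2612.25116.

\bibitem{MZZ26} J. Min, F. Zheng and B. Zhu, {\it Simplicial volume and scalar curvature on closed K\"ahler surfaces}. arXiv:2608.17335.

\bibitem{NZ21} C. Neofytidis and W. Zhang, {\it Geometric structures, the Gromov order, Kodaira dimensions and simplicial volume}. Pacific J. Math. {\bf 315} (2021); arXiv:2008.00592.

\bibitem{Siu98} Y.-T. Siu, {\it Invariance of plurigenera}. Invent. Math. {\bf 134} (1998), 661--673.

\bibitem{Zhang17} W. Zhang, {\it Geometric structures, Gromov norm and Kodaira dimensions}. Adv. Math. {\bf 308} (2017), 1--35.

\end{thebibliography}
\end{document}
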